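\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rr}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\par\noindent{\bf Proof.} }
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Landau-De Gennes minimizers with point defects:\\ optimal rates and selection in the Oseen-Frank limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study global minimizers of the one-constant Landau-De Gennes energy in three dimensions as the elastic constant $L$ tends to zero, allowing the limiting harmonic map to have point defects. For every smooth uniaxial boundary condition we expand the minimal energy up to an error $o(L)$. Each defect lowers the energy by the same amount $\kappa\sqrt L$, so the limit has as many defects as an Oseen-Frank minimizer can have.

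We also find the optimal rate of convergence. In the interior, the minimizer always lies within $CL/(L+d^2)$ of a minimizing harmonic map, where $d$ is the distance to the defects of that map. For an open dense set of boundary conditions this holds up to the boundary, with the limit itself as the harmonic map. An example shows that the last statement can fail for other boundary conditions, but an algebraic rate holds for all of them.
\end{abstract}

\section{Introduction}

A nematic liquid crystal is a fluid of elongated molecules whose axes are locally correlated although their positions are not \cite{dg}. The Oseen-Frank theory records only the mean axis, a unit vector field $n$. In the one-constant approximation its ground states are minimizing harmonic maps into $\mathbb S^2$, and in three dimensions these may have point singularities, or defects. The Landau-De Gennes theory describes the same material by a symmetric traceless matrix $Q$. Its ground states are smooth, each defect being replaced by a small core. After division by the elastic constant $L=\eps^2$, the energy is
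\[
E_\eps(Q;\Omega)=\int_\Omega e_\eps(Q)\,dx,\qquad e_\eps(Q)=\frac12|\nabla Q|^2+\frac{f(Q)}{\eps^2},
\]
\[
f(Q)=-\frac{a^2}{2}\tr Q^2-\frac{b^2}{3}\tr Q^3+\frac{c^2}{4}(\tr Q^2)^2+\text{const},
\]
where $a^2,b^2,c^2>0$ and the constant makes $\min f=0$. The zero set of $f$ is
\[
\N=\Big\{s_+\Big(n\otimes n-\frac13Id\Big):n\in\mathbb S^2\Big\},\qquad s_+=\frac{b^2+\sqrt{b^4+24a^2c^2}}{4c^2}.
\]
Let $Q^{(L)}$ be a global minimizer with a smooth $\N$-valued boundary condition $Q_b$. Let $\M$ be the set of \emph{Oseen-Frank minimizers}, that is, of minimizers of the Dirichlet energy among $\N$-valued maps with this boundary condition, and let $\E_0$ be their energy.

Majumdar and Zarnescu \cite{mz} proved that, along a subsequence, $Q^{(L)}$ converges to an element of $\M$ strongly in $W^{1,2}$, and locally uniformly away from its defects. Nguyen and Zarnescu \cite{nz} upgraded the convergence to $C^{1,\alpha}$ at the boundary and to $C^\infty$ inside. They also obtained the rate $O(L)$ when the limit is \emph{smooth and non-degenerate}. For such limits the term of order $L$ in the energy was found by Di Fratta, Robbins, Slastikov and Zarnescu \cite{drsz}. In the presence of defects less is known. Geng and Zarnescu \cite{gz} showed that the cores have size $O(\sqrt L)$ and blow up to entire minimizers, and that the convergence is uniform outside them, without a rate. Fu, Wang and Wang \cite{fww} bounded $\nabla Q^{(L)}$ in weak $L^3$ and proved that $\int f(Q^{(L)})\le CL^{3/2}$. For the regime of unbounded energy, which we do not consider, see \cite{can,cfw}.

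We determine how fast the convergence is when there are defects, and which elements of $\M$ are favoured. Our main results are the following.

\medskip
$\bullet$ (Proposition~\ref{p:energy}) There is $\kappa=\kappa(a^2,b^2,c^2)>0$ such that, for every $Q_b$,
\[
E_\eps(Q^{(L)};\Omega)=\E_0-\kappa N_*L^{1/2}-\W_*L+o(L).
\]
Here $N_*$ is the largest number of defects of an element of $\M$, and $\W_*$ is the maximum of an explicit renormalized integral $\W$ over the elements with $N_*$ defects. Every limit of $Q^{(L)}$ attains both maxima. Moreover $L^{-3/2}\int f(Q^{(L)})\to\kappa N_*/2$.

$\bullet$ (Proposition~\ref{p:main}(i)) Let $Q_b$ be arbitrary and let $D$ be $\Omega$ with a thin collar removed. For small $L$ there is a minimizing harmonic map $U=U^{(L)}:D\to\N$ such that
\begin{equation}\label{rate}
|Q^{(L)}(x)-U(x)|\le\frac{CL}{L+d(x)^2}\quad(x\in D),\qquad \|Q^{(L)}-U\|_{W^{1,2}(D)}\le CL^{1/4},
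\end{equation}
where $d=\min\{1,\dist(\cdot,\Sing U)\}$. If there is a defect, no $\N$-valued map does better in either estimate (Corollary~\ref{c:sharp}).

$\bullet$ (Proposition~\ref{p:main}(ii)) For an open dense set of boundary conditions, $\M$ consists of a single map $U$, and (\ref{rate}) holds for this fixed map with $D=\Omega$.

$\bullet$ (Propositions~\ref{p:loj} and \ref{p:ex}) For every $Q_b$ there is $\alpha>0$ such that $\dist_{W^{1,2}}(Q^{(L)},\M)\le L^\alpha$ for small $L$. The preceding statement does not extend to every $Q_b$: if $12a^2<7b^2s_+$, there is an example in which $\M=\{U\}$, $U$ is smooth, and $\|Q^{(L)}-U\|_{L^\infty}\ge C^{-1}\sqrt L$.
\medskip

Hardt and Lin \cite[Section 5]{hl} found boundary conditions on a ball with two minimizers having different numbers of defects. By the first result, the one with fewer defects is not a limit of Landau-De Gennes minimizers. We do not determine the internal structure of the cores, nor the best $\alpha$ for exceptional boundary conditions.

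The expansion resembles that of Bethuel, Brezis and H\'elein \cite{bbh} for Ginzburg-Landau vortices, except that here the core energy is small and negative. All the results rest on one estimate in the region between a core and the macroscopic scale (Proposition~\ref{p:neck}). There the linearized equation has twelve slowly varying modes. Six are rotations and translations, and the other six are excluded because a defect carries no net force and no net torque. The blow-up method behind this goes back to Allard and Almgren \cite{aa} and Simon \cite{simon}; see also \cite{gw}. Jacobi fields that include translations of the singularities and satisfy a linearized stationarity condition were used recently by Li \cite{li} to study harmonic maps with generic boundary data.

Section~\ref{s:prel} collects known results, and Section~\ref{s:rep} describes $Q$-tensors near $\N$. Section~\ref{s:limit} contains the estimate near a defect and the energy expansion. Section~\ref{s:rate} proves the optimal rate, and Section~\ref{s:deg} treats degenerate limits. The Jacobi fields of the hedgehog are computed in the Appendix.

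\section{Preliminaries}\label{s:prel}

The domain $\Omega\subset\Rr^3$ is smooth, bounded and simply connected. Boundary conditions belong to the set $\mathcal B$ of maps $s_+(n_b\otimes n_b-\frac13Id)$ with $n_b\in C^\infty(\partial\Omega;\mathbb S^2)$, endowed with the $C^\infty$ topology. We write $S_0$ for the space of symmetric traceless matrices, $A:B=\tr(AB)$, $[A,B]=AB-BA$, and $R\cdot A=RAR^T$ for $R\in SO(3)$. The letter $K$ denotes a constant skew-symmetric matrix. For $\N$-valued maps we set $e_0(U)=\frac12|\nabla U|^2$ and $E_0(U;D)=\int_De_0(U)$. The \emph{hedgehog} is
\[
h(x)=s_+\Big(\frac{x\otimes x}{|x|^2}-\frac13Id\Big),\qquad E_0(h;B_r)=\Theta r,\quad\Theta=8\pi s_+^2 .
\]
For $\eps\ge0$, an \emph{$\eps$-minimizer} in an open set is a map that minimizes $E_\eps$ with respect to compactly supported perturbations and satisfies $|Q|\le\sqrt{2/3}\,s_+$. We use the following known results.

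\medskip
(K1) \cite{mz,su1} The map $Q^{(L)}$ is an $\eps$-minimizer. For $\eps>0$, $\eps$-minimizers are smooth and satisfy
\begin{equation}\label{EL}
\eps^2\Delta Q=f'(Q),
\end{equation}
where $f'$ is the gradient of $f$ in $S_0$, as well as
\begin{equation}\label{mon}
\frac{d}{dr}\frac{E_\eps(Q;B_r)}{r}=\frac1r\int_{\partial B_r}|\partial_rQ|^2+\frac{2}{\eps^2r^2}\int_{B_r}f(Q).
\end{equation}
For $0$-minimizers (\ref{mon}) holds without the last term.

(K2) \cite{bz,su1,bcl} On a ball, $W^{1,2}$ maps into $\N$ lift to $W^{1,2}$ maps into $\mathbb S^2$. The singular points of a $0$-minimizer are isolated, and the tangent maps there are rotated hedgehogs $R\cdot h$. In particular the energy density at a singular point is $\Theta$. The hedgehog is a $0$-minimizer.

(K3) \cite{luck,su1,can,mz,nz} Let $P_k$ be $\eps_k$-minimizers in $D$ with locally bounded energy, where $0\le\eps_k\to0$. A subsequence converges in $W^{1,2}_{loc}$ to a $0$-minimizer $U$, the energy densities converge in $L^1_{loc}$, and $P_k\to U$ in $C^\infty_{loc}(D\setminus\Sing U)$. (The interior estimates of \cite{mz,nz} are local; compare \cite{gz,fww}.)

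(K4) \cite{mz,nz,su2,hl} If $L_k\to0$, a subsequence of $Q^{(L_k)}$ converges to an element of $\M$ in $W^{1,2}(\Omega)$, and in $C^1$ near $\partial\Omega$. Minimizers of $E_0$ in a smooth bounded domain $D$ with smooth boundary values $g$ are smooth near $\partial D$. If $g_k\to g$ in $C^\infty$, a subsequence of minimizers for $g_k$ converges to a minimizer for $g$, in $W^{1,2}(D)$ and smoothly near $\partial D$.
\medskip

The energy is invariant under rotations of the target and translations of the domain. Localizing these variations to a ball $B$ shows that an $\eps$-minimizer, $\eps\ge0$, which is smooth near $\partial B$ satisfies
\begin{equation}\label{flux}
\int_{\partial B}\partial_\nu Q:[K,Q]=0,\qquad\int_{\partial B}\big(e_\eps(Q)\nu_i-\partial_iQ:\partial_\nu Q\big)=0 .
\end{equation}
These identities hold even if $B$ contains singular points.

Let $\pi$ be the nearest point projection onto $\N$. For a smooth $\N$-valued map $u$, the tangential and normal parts of $\Delta u$ are denoted by $\tau(u)$ and $A(u)=D^2\pi(u)(\nabla u,\nabla u)$. The map is harmonic when $\tau(u)=0$. The linearization of $\tau$ at a harmonic map $U$ is the Jacobi operator $J_U$, and a \emph{Jacobi field} is a tangent field $v$ with $J_Uv=0$. If $U=s_+(n\otimes n-\frac13Id)$ and $v=s_+(\psi\otimes n+n\otimes\psi)$ with $\psi\perp n$, then $J_U$ corresponds to $\psi\mapsto(\Delta\psi)^\top+|\nabla n|^2\psi$. In particular it obeys Green's formula.

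\section{Representation formulae near the minimum set}\label{s:rep}

The normal space to $\N$ at $u$ consists of the matrices in $S_0$ that commute with $u$. A direct computation, using $2c^2s_+^2=b^2s_++3a^2$, shows that the Hessian $H_u$ of $f$ on this space has the eigenvalues
\[
\lambda_1=2a^2+\tfrac13b^2s_+\ \text{ on }\Rr u,\qquad\lambda_2=b^2s_+\ \text{ on its orthogonal complement.}
\]
In a thin tubular neighbourhood $\T$ of $\N$ we write $Q=u+z$, with $u=\pi(Q)$ and $z$ normal at $u$. Since $f'(Q)$ is a polynomial in $Q$, it is also normal at $u$. We choose $\T$ so thin that $\pi$ is analytic near $\overline\T$, that $z\mapsto f'(u+z)$ has a smooth inverse, and that $z:f'(u+z)\ge C^{-1}|z|^2$.

For a map $u=s_+(n\otimes n-\frac13Id)$, put $M=\sum_i\partial_in\otimes\partial_in-\frac12|\nabla n|^2(Id-n\otimes n)$. Then $A(u)=2s_+M-3|\nabla n|^2u$. We define
\begin{equation}\label{YW}
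\begin{aligned}
Y(u)&=H_u^{-1}A(u)=\frac{2s_+}{\lambda_2}M-\frac{3}{\lambda_1}|\nabla n|^2u,\\
W(u)&=\frac12A(u):Y(u)=\frac{3s_+^2}{\lambda_1}|\nabla n|^4+\frac{2s_+^2}{\lambda_2}|M|^2 .
\end{aligned}
\end{equation}
These are the corrector of \cite{nz} and the corresponding energy density of \cite{drsz}. For the hedgehog, $\int_{|x|>r}W(h)=\omega/r$ with $\omega=48\pi s_+^2/\lambda_1$.

\begin{lemma}\label{l:split}
If $Q=u+z$ takes values in $\T$, and $\tilde z=z-\eps^2Y(u)$, then
\[
e_\eps(Q)=\frac12|\nabla u|^2-\eps^2W(u)+\frac{H_u\tilde z:\tilde z}{2\eps^2}+\frac12|\nabla z|^2+O\Big(\frac{|z|^3}{\eps^2}\Big).
\]
\end{lemma}

\pf Differentiating $z:\partial_iu=0$ gives $\nabla z:\nabla u=-z:A(u)$. Also $f(Q)=\frac12H_uz:z+O(|z|^3)$. It remains to complete the square. $\Box$

\begin{lemma}\label{l:lin}
Let $0<\eps\le1$. Let $Q=u+z$ be a $\T$-valued solution of (\ref{EL}), or a smooth harmonic map (so that $z=0$). Let $V$ be a smooth harmonic map.

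(i) Let $G'\Subset G$. For each $l$, with constants depending on bounds for finitely many derivatives of $Q$ and $V$ in $G$,
\[
\|z\|_{C^l(G')}+\|\tau(u)\|_{C^l(G')}\le C\eps^2,\qquad\|Q-V\|_{C^l(G')}\le C\big(\sup_G|Q-V|+\eps^2\big).
\]
For solutions of (\ref{EL}) we also have $|z-\eps^2Y(u)|\le C\eps^4$ in $G'$. If $Q_k,V_k\to U$ smoothly, $\sigma_k\to0$, $\eps_k^2=o(\sigma_k)$ and $(Q_k-V_k)/\sigma_k$ is locally bounded, then a subsequence of this quotient converges in $C^\infty_{loc}$ to a Jacobi field along $U$.

(ii) Let $G$ be a collar of $\partial D$ in a smooth domain $D$, and $G'$ a thinner collar. Suppose that $Q,V$ are bounded in $C^1(G)$ and $|z|\le C\eps^2$ on $\partial G$. Then $|z|\le C\eps^2$ in $G$, and
\[
\|u-V\|_{W^{1,4}(G')}\le C\big(\sup_G|Q-V|+\|u-V\|_{C^2(\partial D)}\big).
\]
If $Q$ equals a fixed smooth $\N$-valued map on $\partial D$, then in $G'$ we also have $|\nabla z|\le C\eps$, $\|u\|_{C^{2,1/2}}\le C$ and $\|\tau(u)\|_{C^{0,1/2}}\le C\eps^{1/2}$.
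\end{lemma}

\pf Since $\Delta Q$ is normal at $u$, we have $D\pi(Q)\Delta Q=0$, and
\begin{equation}\label{equ}
\Delta u=D^2\pi(Q)(\nabla Q,\nabla Q),\qquad\tau(u)=-(\Delta z)^\top,\qquad\Delta Q=A(u)+(\Delta z)^\perp .
\end{equation}

(i) For a solution of (\ref{EL}), $z$ is a smooth function of $u$ and $f'(Q)=\eps^2\Delta Q$, of the form $\eps^2H_u^{-1}\Delta Q+O(\eps^4|\Delta Q|^2)$. With (\ref{equ}), this gives the assertions on $z$ and $\tau(u)$. The difference $u-V$ solves a linear system with principal part $\Delta$, controlled coefficients and right-hand side $\tau(u)$. Schauder estimates give the bound on $Q-V$. The last assertion follows on dividing this system by $\sigma_k$.

(ii) By (\ref{equ}), $\Delta u$ is bounded. For a solution of (\ref{EL}), at an interior maximum of $|z|$ we therefore have $0\ge z:\Delta z\ge C^{-1}\eps^{-2}|z|^2-C|z|$. Hence $|z|\le C\eps^2$, and $\Delta Q$ is bounded. It follows that
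\[
\Delta(u-V)=\partial_i\big[D^2\pi(Q)\big(\partial_i(Q+V),Q-V\big)\big]+O(|Q-V|),
\]
and the $W^{1,4}$ estimate for the Dirichlet problem applies.

Finally suppose $z=0$ on $\partial D$. Since $|z|\le C\eps^2$ and $|\Delta z|\le C$, elliptic estimates at scale $\eps$ give $|\nabla z|\le C\eps$ and $\|\nabla z\|_{C^{0,1/2}}\le C\eps^{1/2}$. The first equation in (\ref{equ}) then bounds $u$ in $C^{1,1/2}$, hence in $C^{2,1/2}$. It also bounds $\tau(u)=D^2\pi(Q)(\nabla Q,\nabla Q)-D^2\pi(u)(\nabla u,\nabla u)$ as stated. $\Box$

\section{The limiting harmonic map}\label{s:limit}

\subsection{The analysis near a defect}

Fix positive numbers $\eps_k\to0$. A \emph{defect sequence} at $p$ is a sequence $P_k$ converging as in (K3), near $p$, to a map that is singular at $p$. We allow two cases: all $P_k$ are $\eps_k$-minimizers, or all are $0$-minimizers.

On a small sphere around $p$, the map $\pi(P_k)$ is homotopically nontrivial for large $k$. Hence there are points $p_k\to p$ with $P_k(p_k)\notin\T$ in the first case, and $p_k\in\Sing P_k$ in the second. We call them \emph{centres}. The next lemma uses a density comparison as in \cite{mp,gz}.

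\begin{lemma}\label{l:scales}
Put $\eps_k'=\eps_k$ in the first case and $\eps_k'=0$ in the second.

(i) If $r_k\to0$ and $\eps'_k/r_k\to0$, a subsequence of $P_k(p_k+r_k\,\cdot)$ converges in $C^\infty_{loc}(\Rr^3\setminus\{0\})$ to a rotated hedgehog.

(ii) There are $\Lambda,\delta>0$ such that, for large $k$ and $0<r=|x-p_k|\le4\delta$, we have $|\nabla^lP_k(x)|\le C_l(\eps_k'+r)^{-l}$, and $P_k(x)\in\T$ if $r\ge\Lambda\eps_k'$.

(iii) In the second case $p_k$ is the only singular point near $p$. By decreasing $\delta$ we can make the maps $P_k(p_k+r\,\cdot)$, for $r\le\delta$ and large $k$, as close as we wish to rotated hedgehogs in $C^2(\{\frac14\le|x|\le4\})$.
\end{lemma}

\pf (i) The limit of $P_k$ has density $\Theta$ at $p$. By (\ref{mon}), the rescaled maps have energy at most $(\Theta+o(1))T$ in each ball $B_T$. By (K3), a subsequence converges to an entire $0$-minimizer $V$ with $E_0(V;B_T)\le\Theta T$. The origin is singular for $V$, since smooth convergence there would contradict the choice of $p_k$. Thus $E_0(V;B_T)=\Theta T$ for all $T$. By (\ref{mon}), $V$ is homogeneous, so it is a rotated hedgehog.

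(ii) and (iii) follow by contradiction. Suppose an assertion fails at distances $r_k$ from the centres. If $r_k$ stays away from $0$ we contradict (K3). If $r_k=O(\eps_k')$ we contradict the elliptic estimates for (\ref{EL}) at scale $\eps_k$. Otherwise we contradict (i). $\Box$

\begin{lemma}\label{l:liou}
Let $v$ be a Jacobi field along $h$ in $\Rr^3\setminus\{0\}$ with $|v|\le C(|x|^{-2}+|x|^{3/2})$. Suppose that, for all $K$ and $i$,
\begin{equation}\label{linflux}
\int_{\partial B_1}\partial_rv:[K,h]=0,\qquad\int_{\partial B_1}\big((\nabla h:\nabla v)x_i-\partial_ih:\partial_rv\big)=0 .
\end{equation}
Then $v=[K,h]-q\cdot\nabla h$ for some $K$ and some $q\in\Rr^3$.
\end{lemma}

The proof is in the Appendix. For $\gamma=(R,q)\in SO(3)\times\Rr^3$ we write $(\gamma U)(x)=R\cdot U(x-q)$.

\begin{proposition}\label{p:neck}
Let $Q_k$ and $U_k$ be defect sequences at $p$, with centres $y_k$ and $p_k$, the $U_k$ being $0$-minimizers. Put $\hat U_k=U_k(p_k+\cdot)$ and let $\delta$ be small. Suppose that $0<\sigma_k\le1$ and $|Q_k-U_k|=O(\sigma_k+\eps_k^2)$ on each compact subset of $B_{4\delta}(p)\setminus\{p\}$. Then there are $\gamma_k=(R_k,q_k)$ with $|q_k-y_k|\le C\eps_k$ such that, for large $k$ and $r=|x-q_k|\le\delta$,
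\[
|Q_k(x)-\gamma_k\hat U_k(x)|\le Cw_k(r),\qquad w_k(r)=\frac{\eps_k^2}{r^2}+\sigma_kr^{3/2}.
\]
\end{proposition}

\pf Translate so that $y_k=0$. Put
\[
A_r=\{r/2\le|x|\le2r\},\qquad G_r=SO(3)\times\overline B_{r/16},\qquad|\gamma-\gamma'|_r=|R-R'|+|q-q'|/r .
\]

{\it Step 1: comparison of scales.} The map $\gamma\mapsto\gamma h$ from $G_2$ to $C(\{1\le|x|\le2\})$ is an injective immersion. Indeed, by analyticity an identity $\gamma h=\gamma'h$, or $[K,h]=q\cdot\nabla h$, extends from an open set to all points where both sides are defined. The singular behaviour then determines the translation, and the rotation follows. So this map is bi-Lipschitz, a property that survives $C^1$-small perturbations of $h$. By Lemma~\ref{l:scales}(iii), for $r\le\delta$ and $\gamma,\gamma'\in G_{2r}$,
\begin{equation}\label{bilip}
C^{-1}|\gamma-\gamma'|_r\le\sup_{r\le|x|\le2r}|\gamma\hat U_k-\gamma'\hat U_k|\le\sup_{A_r}|\gamma\hat U_k-\gamma'\hat U_k|\le C|\gamma-\gamma'|_r .
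\end{equation}
The last inequality also holds if $\gamma\in G_r$ and $\gamma'\notin G_{2r}$, because the maps are bounded. For $\eps_k\le r\le\delta$ define
\[
\xi_k(r)=\min_{\gamma\in G_r}\sup_{A_r}|Q_k-\gamma\hat U_k|,\qquad M_k=\sup_{\eps_k\le r\le\delta}\frac{\xi_k(r)}{w_k(r)},
\]
and let $\gamma_k(r)$ attain the minimum. If $r\le s\le2r$, then (\ref{bilip}) gives $|\gamma_k(r)-\gamma_k(s)|_r\le CM_kw_k(r)$. We sum this over dyadic scales. The sums of $w_k(t)$ and of $tw_k(t)$ are dominated by their first and last terms. Hence, for all $r,s\in[\eps_k,\delta]$,
\begin{equation}\label{chain}
|\gamma_k(r)-\gamma_k(s)|_r+\sup_{A_r}|Q_k-\gamma_k(s)\hat U_k|\le CM_k\Big(w_k(r)+\Big(1+\frac sr\Big)w_k(s)\Big).
\end{equation}

{\it Step 2: $M_k$ is bounded.} Otherwise $M_k\to\infty$ along a subsequence. Choose $s_k$ with $\mu_k:=\xi_k(s_k)\ge\frac12M_kw_k(s_k)$. Then $(\eps_k/s_k)^2=o(\mu_k)$, and since $\mu_k$ is bounded, $\eps_k/s_k\to0$. Also $s_k\to0$, since otherwise the choice $\gamma=(Id,p_k)$ and the hypothesis would give $\mu_k=O(w_k(s_k))$.

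By Lemma~\ref{l:scales}(i) we may assume that $Q_k(s_k\,\cdot)$ and $\hat U_k(s_k\,\cdot)$ converge to rotated hedgehogs. Therefore $\mu_k\to0$, and the translation part of $\gamma_k(s_k)$ is $o(s_k)$. After a fixed rotation of the target, both
\[
\tilde Q_k=Q_k(s_k\,\cdot)\qquad\text{and}\qquad V_k=(\gamma_k(s_k)\hat U_k)(s_k\,\cdot)
\]
converge to $h$. By (\ref{chain}), $|\tilde Q_k-V_k|\le C\mu_k(|x|^{-2}+|x|^{3/2})$ on sets that exhaust $\Rr^3\setminus\{0\}$. By Lemma~\ref{l:lin}(i), a subsequence of $(\tilde Q_k-V_k)/\mu_k$ converges smoothly to a Jacobi field $v$ with the same growth.

Both $\tilde Q_k$ and $V_k$ satisfy (\ref{flux}) on $\partial B_1$, where the potential term is $O(\eps_k^2/s_k^2)=o(\mu_k)$. We subtract, divide by $\mu_k$ and use $\partial_rh=0$. This gives (\ref{linflux}), so $v=[K,h]-q\cdot\nabla h$ by Lemma~\ref{l:liou}. Now replace $\gamma_k(s_k)=(R,q')$ by $(e^{\mu_kK}R,\,q'+\mu_ks_kq)$, which still lies in $G_{s_k}$. The error on $A_{s_k}$ becomes $o(\mu_k)$, contradicting the definition of $\mu_k$.

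{\it Step 3: conclusion.} Let $s=\min\{\delta,(\eps_k^2/\sigma_k)^{2/7}\}$ and $\gamma_k=\gamma_k(s)$. For this $s$ we have $(1+s/r)w_k(s)\le Cw_k(r)$ for all $r\in[\eps_k,\delta]$. Thus (\ref{chain}) gives $|Q_k-\gamma_k\hat U_k|\le Cw_k(|x|)$ for $\eps_k\le|x|\le2\delta$. With $r=\eps_k$ it also gives $|q_k|\le C\eps_k$. The assertion is trivial where $|x-q_k|=O(\eps_k)$, and elsewhere $|x|$ and $|x-q_k|$ are comparable. $\Box$

\medskip
A \emph{core} is a $1$-minimizer $\Phi$ on $\Rr^3$ such that $|\nabla^l(\Phi-h)|\le C_l|x|^{-2-l}$ for $|x|\ge1$ and all $l\ge0$.

\begin{corollary}\label{c:neck}
(i) If a $0$-minimizer $V$ is singular at $p$, there is $R\in SO(3)$ such that $|\nabla^l(V(p+x)-R\cdot h(x))|\le C_l|x|^{3/2-l}$ for small $|x|$.

(ii) Let $Q_k=u_k+z_k$ be a defect sequence of $\eps_k$-minimizers. There are $\gamma_k=(R_k,q_k)$, with $q_k$ within $C\eps_k$ of the centre, such that for $\Lambda\eps_k\le r=|x-q_k|\le\delta$,
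\begin{equation}\label{neck}
|\nabla^l(Q_k-\gamma_kh)|\le C_lr^{-l}\big(\eps_k^2r^{-2}+r^{3/2}\big),
\end{equation}
\begin{equation}\label{zest}
|\nabla^lz_k|+r^2|\nabla^l\tau(u_k)|\le C_l\eps_k^2r^{-2-l},\qquad|z_k-\eps_k^2Y(u_k)|\le C\eps_k^4r^{-4}.
\end{equation}
A subsequence of $R_k^T\cdot Q_k(q_k+\eps_k\,\cdot)$ converges in $C^\infty_{loc}(\Rr^3)$ to a core.
\end{corollary}

\pf Apply Proposition~\ref{p:neck} with $U_k=h(\cdot-p)$ and $\sigma_k=1$. For (i), take $Q_k=V$ and let $k\to\infty$. The remaining bounds follow from Lemma~\ref{l:scales}(ii) and Lemma~\ref{l:lin}(i), applied on rescaled shells, after adjusting $\Lambda$ and $\delta$. A smooth limit of $1$-minimizers is a $1$-minimizer, and (\ref{neck}) gives its decay. $\Box$

\medskip
In particular cores exist, because on the unit ball the boundary condition $h$ forces every limit to be singular.

\subsection{The expansion of the energy}

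Let $\eps^2\le\eta\rho^2$ with $\eta$ small, and let $\mathcal A=\{\rho<|x|<\rho'\}$ with $\rho'\le2\rho$. A map $P=u+z$ is \emph{matched} on $\mathcal A$ if, there,
\[
|u-h|+\rho|\nabla(u-h)|\le C_0\eta,\qquad|z-\eps^2Y(h)|\le C_0\eta\eps^2\rho^{-2},\qquad|\nabla z|\le C_0\eps^2\rho^{-3}.
\]
The case $\eps=0$, $z=0$ is included. The constants below depend on $C_0$.

\begin{lemma}\label{l:match}
(i) A matched map satisfies $E_\eps(P;\mathcal A)=\Theta(\rho'-\rho)+\omega\eps^2(1/\rho'-1/\rho)+O(\rho\eta^2)$.

(ii) If $\rho'=2\rho$ and $P_1,P_2$ are matched, there is a matched map equal to $P_1$ near $\partial B_\rho$ and to $P_2$ near $\partial B_{2\rho}$. If moreover both are defined on $B_{2\rho}$ and $P_2$ is an $\eps$-minimizer, then $E_\eps(P_2;B_\rho)\le E_\eps(P_1;B_\rho)+O(\rho\eta^2)$.
\end{lemma}

\pf (i) By Lemma~\ref{l:split}, $e_\eps(P)=\frac12|\nabla u|^2-\eps^2W(h)+O(\eta^2\rho^{-2})$. Since $\partial_rh=0$, integration by parts produces no boundary terms, and
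\[
E_0(u;\mathcal A)-E_0(h;\mathcal A)=\int_{\mathcal A}\tfrac12|\nabla(u-h)|^2-\Delta h:(u-h).
\]
As $\Delta h$ is normal to $\N$, we have $|\Delta h:(u-h)|\le C\rho^{-2}|u-h|^2$. So the right-hand side is $O(\rho\eta^2)$.

(ii) With a radial cut-off $\chi$, take $u=\pi(\chi u_1+(1-\chi)u_2)$, and let $z$ be the normal component at $u$ of $\chi z_1+(1-\chi)z_2$. This map is matched, with a larger $C_0$. Extend it by $P_1$ inside $B_\rho$, compare with $P_2$, and use (i). $\Box$

\begin{lemma}\label{l:core}
There is $\kappa>0$ such that every core satisfies
\[
E_1(\Phi;B_T)=\Theta T-\kappa+\frac\omega T+O(T^{-3})\quad(T\to\infty),\qquad\int_{\Rr^3}f(\Phi)=\frac\kappa2 .
\]
\end{lemma}

\pf By Lemma~\ref{l:lin}(i), $\Phi$ is matched at every large radius $\rho=T$, with $\eps=1$ and $\eta=T^{-2}$. By Lemma~\ref{l:match}(i), the quantity $E_1(\Phi;B_T)-\Theta T-\omega/T$ varies by $O(T^{-3})$ on $[T,2T]$. It therefore converges at this rate, to a limit $-\kappa_\Phi$. Lemma~\ref{l:match}(ii), applied to two cores in both orders, shows that $\kappa_\Phi$ does not depend on $\Phi$.

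Now integrate (\ref{mon}) from $T$ to $\infty$. Since $|\partial_r\Phi|\le Cr^{-3}$ and $f(\Phi)\le Cr^{-4}$, we get $\Theta T-E_1(\Phi;B_T)\to2\int f(\Phi)$. This integral is positive, because a smooth map on $\Rr^3$ asymptotic to $h$ cannot take all its values in $\N$. $\Box$

\medskip
Let $V\in\M$ have the singular points $p_1,\dots,p_{N(V)}$, and put $\Omega_\rho=\Omega\setminus\bigcup_jB_\rho(p_j)$. By Corollary~\ref{c:neck}(i), $|W(V)-W(h(\cdot-p_j))|\le C|x-p_j|^{-5/2}$ near $p_j$. Hence there is a number $\W(V)$ such that
\begin{equation}\label{Wren}
\int_{\Omega_\rho}W(V)-\frac{N(V)\omega}{\rho}=\W(V)+O(\rho^{1/2}).
\end{equation}

\begin{proposition}\label{p:energy}
Let $Q_b\in\mathcal B$. The maxima $N_*=\max_\M N$ and $\W_*=\max\{\W(V):V\in\M,\ N(V)=N_*\}$ exist, and as $L=\eps^2\to0$,
\[
E_\eps(Q^{(L)};\Omega)=\E_0-\kappa N_*\eps-\W_*\eps^2+o(\eps^2),\qquad\eps^{-3}\int_\Omega f(Q^{(L)})\to\frac{\kappa N_*}2 .
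\]
Every limit $U$ of a sequence $Q^{(L_k)}$, $L_k\to0$, satisfies $N(U)=N_*$ and $\W(U)=\W_*$.
\end{proposition}

\pf Put $\rho=\eps^{4/7}$ and $\eta=\eps^2\rho^{-2}=\rho^{3/2}$. Then $\rho\eta^2=\eps^4\rho^{-3}=\eps^2\rho^{1/2}=\eps^{16/7}$. Fix a core $\Phi$. The map $\Phi(\cdot/\eps)$ is matched on $B_{2\rho}\setminus B_\rho$, and by Lemma~\ref{l:core} its energy in $B_\rho$ is
\begin{equation}\label{inner}
\Theta\rho-\kappa\eps+\omega\eps^2/\rho+O(\eps^{16/7}).
\end{equation}
Below, ``matched'' is understood after a translation and a rotation of the target.

{\it Upper bound.} Let $V\in\M$. On $\Omega_\rho$ put $P=V+\eps^2\chi Y(V)$, where $\chi=\min\{1,\dist(\cdot,\partial\Omega)/\eps\}$. The layer $\{\chi<1\}$ contributes an error $O(\eps^3)$ in Lemma~\ref{l:split}, and the rest of $\Omega_\rho$ an error $O(\eps^4\rho^{-3})$. By (\ref{mon}), $E_0(V;\Omega_\rho)\le\E_0-N(V)\Theta\rho$. Hence
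\[
E_\eps(P;\Omega_\rho)\le\E_0-N(V)\Theta\rho-\eps^2\int_{\Omega_\rho}W(V)+O(\eps^{16/7}).
\]
By Corollary~\ref{c:neck}(i), $P$ is matched around each $p_j$. Use Lemma~\ref{l:match} to glue a rotated copy of $\Phi((\cdot-p_j)/\eps)$ into each ball. With (\ref{Wren}) and (\ref{inner}) we obtain
\begin{equation}\label{upper}
E_\eps(Q^{(L)};\Omega)\le\E_0-\kappa N(V)\eps-\W(V)\eps^2+O(\eps^{16/7}).
\end{equation}

{\it Lower bound.} Let $Q_k=Q^{(L_k)}\to U$ as in (K4), and write $\eps=\eps_k$, $N=N(U)$. Corollary~\ref{c:neck}(ii) gives $\gamma_k^j=(R_k^j,q_k^j)$ at each singular point, and shows that $Q_k$ is matched around $q_k^j$. By Lemma~\ref{l:match}(ii) with $P_2=\Phi(\cdot/\eps)$, the energy of $Q_k$ in each ball $B_\rho(q_k^j)$ is bounded below by (\ref{inner}).

Let $\Omega_k$ be the complement of these balls in $\Omega$. There $Q_k=u_k+z_k$, with $z_k$ bounded by (\ref{zest}) near the defects and by $C\eps^2$ elsewhere (Lemma~\ref{l:lin}). So Lemma~\ref{l:split} gives
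\[
E_\eps(Q_k;\Omega_k)\ge E_0(u_k;\Omega_k)-\eps^2\int_{\Omega_k}W(u_k)-O(\eps^{16/7}).
\]
Let $\hat u_k$ be the $\N$-valued map obtained by gluing $\gamma_k^jh$ in $B_\rho(q_k^j)$ to $u_k$ outside $B_{2\rho}(q_k^j)$, by Lemma~\ref{l:match} with $\eps=0$. Its boundary values are $Q_b$, so
\[
\E_0\le E_0(\hat u_k;\Omega)=N\Theta\rho+E_0(u_k;\Omega_k)+O(\eps^{16/7}).
\]
For $\rho\le r=|x-q_k^j|\le\delta$, (\ref{neck}) gives $|W(u_k)-W(\gamma_k^jh)|\le Cr^{-5/2}$, which is integrable. Away from the defects $u_k\to U$ in $C^1$. Therefore $\int_{\Omega_k}W(u_k)-N\omega/\rho\to\W(U)$. Adding these estimates,
\begin{equation}\label{lower}
E_\eps(Q_k;\Omega)\ge\E_0-\kappa N(U)\eps-\W(U)\eps^2+o(\eps^2).
\end{equation}

Comparing (\ref{upper}) and (\ref{lower}) shows that $N(V)\le N(U)$ for all $V\in\M$, and that $\W(V)\le\W(U)$ when equality holds. Every sequence $L_k\to0$ has a subsequence of this kind, so the expansion follows.

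Finally, $f(Q_k)\le C\eps^4(\eps+r)^{-4}$ near each defect and $f(Q_k)\le C\eps^4$ elsewhere. We rescale by $\eps$ and use Corollary~\ref{c:neck}(ii), dominated convergence and Lemma~\ref{l:core}. Each defect contributes $\kappa/2$ to the limit of $\eps^{-3}\int f(Q_k)$. $\Box$

\section{The rate of convergence}\label{s:rate}

\subsection{Non-degenerate limits}

Let $U$ minimize $E_0$ in a smooth bounded domain $D$, with smooth boundary values. A Jacobi field $v$, smooth on $\overline D\setminus\Sing U$, is \emph{admissible} if at each singular point $p$ there are $K$ and $q$ with
\[
v=[K,U]-q\cdot\nabla U+O(|x-p|^{3/2}).
\]
Thus the defects may rotate and move. We call $U$ \emph{non-degenerate} if the only admissible Jacobi field vanishing on $\partial D$ is zero.

\begin{proposition}\label{p:rate}
Let $U$ be non-degenerate in $D$, let $0<\eps_k\to0$, $L_k=\eps_k^2$, and let $Q_k,U_k\to U$ in $W^{1,2}(D)$. Assume one of the following.

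(a) $D=\Omega$, $Q_k=Q^{(L_k)}$ and $U_k=U$.

(b) $D\Subset\Omega$, $Q_k=Q^{(L_k)}$ converges smoothly near $\partial D$, and $U_k$ minimizes $E_0$ in $D$ with boundary values $\pi(Q_k)$.

(c) $Q_k$ and $U_k$ minimize $E_0$ in $D$, and their boundary values converge in $C^\infty$ and differ by at most $\eps_k^2$ in $C^2(\partial D)$.

\noindent Put $d_k=\min\{1,\dist(\cdot,\Sing U_k)\}$. Then for large $k$,
\begin{equation}\label{ratek}
|Q_k-U_k|\le C\eps_k^2(\eps_k+d_k)^{-2}\quad\text{in }D.
\end{equation}
\end{proposition}

\pf Let $\sigma_k=\sup_Dd_k^2|Q_k-U_k|$. The maps are bounded and converge uniformly away from $\Sing U$, so $\sigma_k\to0$. It suffices to prove that $\sigma_k\le C\eps_k^2$. Suppose instead that $\eps_k^2=o(\sigma_k)$ along a subsequence.

By Lemma~\ref{l:lin}, a subsequence of $v_k=(Q_k-U_k)/\sigma_k$ converges to a Jacobi field $v$, locally uniformly on $\overline D\setminus\Sing U$. Near $\partial D$ this follows from the $W^{1,4}$ bound in part (ii) and from $z_k=o(\sigma_k)$. We have $v=0$ on $\partial D$, and $v$ is smooth up to $\partial D$ by elliptic regularity.

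Let $p\in\Sing U$, and let $p_k\to p$ be the singular point of $U_k$ near $p$. Proposition~\ref{p:neck} applies with this $\sigma_k$ and gives $\gamma_k=(R_k,q_k)$. At a fixed distance from $p$, both $\gamma_k\hat U_k$ and $U_k$ are within $C\sigma_k$ of $Q_k$. So (\ref{bilip}) gives
\[
|R_k-Id|+|q_k-p_k|\le C\sigma_k .
\]
Along a subsequence, $(R_k-Id)/\sigma_k\to K$ and $(q_k-p_k)/\sigma_k\to q$. Dividing the estimate of Proposition~\ref{p:neck} by $\sigma_k$, we obtain in the limit $|v-[K,U]+q\cdot\nabla U|\le C|x-p|^{3/2}$. Hence $v$ is admissible, and so $v=0$.

It remains to show that the supremum defining $\sigma_k$ is not approached near a defect. If $d_k\le C'\sigma_k$, then $d_k^2|Q_k-U_k|\le C\sigma_k^2$. If $C'\sigma_k\le d_k\le\delta/2$ with $C'$ large, then $|\gamma_k\hat U_k-U_k|\le C\sigma_k/d_k$ by Lemma~\ref{l:scales}(ii). Thus in both cases
\[
d_k^2|v_k|\le C(\eps_k^2/\sigma_k+\sigma_k+d_k).
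\]
So $d_k^2|v_k|\le\frac12$ in a fixed neighbourhood of $\Sing U$ for large $k$. Outside it $v_k\to0$ uniformly. This contradicts $\sup d_k^2|v_k|=1$. $\Box$

\begin{corollary}\label{c:sharp}
In cases (a) and (b), $\|Q_k-U_k\|_{W^{1,2}(D)}\le C\eps_k^{1/2}$. If $U$ has a singular point in $D$, then every $V\in W^{1,2}(D;\N)$ satisfies
\[
|Q_k-V|\ge C^{-1}\eps_k^2d_k^{-2}\ \text{ where }\Lambda\eps_k\le d_k\le\delta,\qquad\|Q_k-V\|_{W^{1,2}(D)}\ge C^{-1}\eps_k^{1/2},
\]
for suitable $\Lambda,\delta$ and large $k$. In case (a), along a subsequence, there are cores $\Phi_j$ and rotations $R_j$ such that
\[
Q_k-U-\sum_{p_j\in\Sing U}R_j\cdot(\Phi_j-h)\Big(\frac{\cdot-p_j}{\eps_k}\Big)
\]
is $o(1)$ in $L^\infty(\Omega)$ and $o(\eps_k^{1/2})$ in $W^{1,2}(\Omega)$.
\end{corollary}

\pf By (\ref{ratek}), the centres of $Q_k$ lie within $C\eps_k$ of $\Sing U_k$. Lemmas~\ref{l:lin} and \ref{l:scales} then give
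\[
|\nabla^l(Q_k-U_k)|\le C_l\,\eps_k^2(\eps_k+d_k)^{-2}d_k^{-l}\quad\text{for }d_k\le\delta,
\]
and $\|\nabla(Q_k-U_k)\|_{L^2}=O(\eps_k)$ on the rest of $D$. Integration gives the upper bound.

For the lower bounds, note that $|Q_k-V|\ge|z_k|$ and, by (\ref{YW}), $|Y(u_k)|\ge C^{-1}|\nabla u_k|^2$. The pointwise bound now follows from (\ref{neck}) and (\ref{zest}). It implies $\|Q_k-V\|_{L^6}\ge C^{-1}\eps_k^{1/2}$, and the Sobolev inequality applies.

In case (a), $U(p_j+\eps_k\,\cdot)\to R_j\cdot h$ uniformly on bounded sets, by Corollary~\ref{c:neck}(i). A subsequence of $R_j^T\cdot Q_k(p_j+\eps_k\,\cdot)$ converges smoothly to a $1$-minimizer $\Phi_j$, which is a core by the displayed bounds. The same bounds and dominated convergence give the last assertion. $\Box$

\subsection{Removing the non-degeneracy hypothesis}

Let $\E(g)$ be the minimum of $E_0$ in $D$ with boundary values $g$. Let $U_1$ be a minimizer for $g_1$, and let $g_2$ be close to $g_1$. Extend $g_2-g_1$ by a fixed bounded linear operator to a function supported in a collar of $\partial D$. Using $\pi(U_1+g_2-g_1)$ as a competitor, we find
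\begin{equation}\label{concave}
\E(g_2)\le\E(g_1)+\int_{\partial D}\partial_\nu U_1:(g_2-g_1)+C\|g_2-g_1\|_{C^1}^2 .
\end{equation}
By (K4), $C$ is locally uniform in $g_1$ for the $C^\infty$ topology. The next lemma says that a matching lower bound forces non-degeneracy.

\begin{lemma}\label{l:crit}
Let $g$ be a smooth boundary condition on $\partial D$. Suppose there is a family of smooth curves $g_t$ of boundary conditions with $g_0=g$, whose velocities $\dot g_0$ are $L^2$-dense in the tangent fields along $g$, and each of which satisfies
\begin{equation}\label{second}
\liminf_{t\to0}t^{-2}\big(\E(g_t)+\E(g_{-t})-2\E(g)\big)>-\infty .
\end{equation}
Then the minimizer for $g$ is unique and non-degenerate.
\end{lemma}

\pf Let $U,V$ be minimizers. Apply (\ref{concave}) with $U$ and $g_t$, and with $V$ and $g_{-t}$. Then (\ref{second}) gives $\int_{\partial D}(\partial_\nu U-\partial_\nu V):\dot g_0=0$, so $\partial_\nu U=\partial_\nu V$. The function $w=U-V$, extended by zero, satisfies $|\Delta w|\le C(|w|+|\nabla w|)$ locally away from the singular points. By unique continuation \cite{ar}, $U=V$.

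Now let $v$ be an admissible Jacobi field vanishing on $\partial D$, with parameters $K_j,q_j$ at $p_j$. Put $\tilde U_t=\pi(U+g_t-g)$, with the extension above, and $\psi=\partial_t\tilde U_t|_{t=0}$. Let $V^j_t=e^{tK_j}\cdot U(\cdot-tq_j)$. For small $\rho$, let $\chi_j$ be a standard cut-off equal to $1$ on $B_\rho(p_j)$ and supported in $B_{2\rho}(p_j)$. For small $t$ define
\[
U_t=\pi\Big(\tilde U_t+tv+\sum_j\chi_j(V^j_t-U-tv)\Big).
\]
Then $U_t=g_t$ on $\partial D$ and $U_t=V_t^j$ in $B_\rho(p_j)$. Also
\[
\dot U_0=\psi+v_\rho,\qquad v_\rho=v-\sum_j\chi_j(v-\dot V_0^j).
\]
For $B=B_{\rho/2}(p_j)$, the identities (\ref{flux}) give
\[
\frac d{dt}E_0(V_t^j;B)=-\int_{\partial B}e_0(V_t^j)\,q_j\cdot\nu=\int_{\partial B}\partial_\nu V^j_t:\dot V^j_t .
\]
This cancels the boundary term on $\partial B$ in the first variation outside $B$. Therefore
\[
\frac d{dt}E_0(U_t;D)=-\int_D\tau(U_t):\dot U_t+\int_{\partial D}\partial_\nu U_t:\dot g_t ,
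\]
where $\tau(U_t)=0$ near the singular points. The same formula holds for $\tilde U_t$. Differentiating both at $t=0$ and using Green's formula,
\[
\frac{d^2}{dt^2}\Big|_{t=0}\big(E_0(U_t;D)-E_0(\tilde U_t;D)\big)=2\int_{\partial D}\partial_\nu v:\dot g_0-\int_DJ_Uv_\rho:v_\rho .
\]
Near $p_j$, the field $v-\dot V_0^j$ is a Jacobi field of size $O(r^{3/2})$, so its gradient is $O(r^{1/2})$. Hence $J_Uv_\rho=O(\rho^{-1/2})$, and it is supported in the shells $\rho\le r\le2\rho$, where $v_\rho=O(\rho^{-1})$. The last integral is thus $O(\rho^{3/2})$.

Since $\E(g_t)\le E_0(U_t;D)$ with equality at $t=0$, letting $\rho\to0$ and using (\ref{second}) bounds $\int_{\partial D}\partial_\nu v:\dot g_0$ from below by a constant independent of $v$. We may replace $v$ by any real multiple, so this integral vanishes. Hence $\partial_\nu v=0$, and $v=0$ by unique continuation. $\Box$

\begin{proposition}\label{p:main}
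(i) Let $Q_b\in\mathcal B$ and $D=\{x\in\Omega:\dist(x,\partial\Omega)>t_0\}$, with $t_0>0$ sufficiently small. For small $L$, let $U^{(L)}$ minimize $E_0$ in $D$ with boundary values $\pi(Q^{(L)})$. Then (\ref{rate}) holds with $U=U^{(L)}$ and $C$ independent of $L$.

(ii) The set $\mathcal G$ of those $Q_b\in\mathcal B$ for which $\M$ consists of a single, non-degenerate map $U$ is open and dense in $\mathcal B$. For $Q_b\in\mathcal G$, (\ref{rate}) holds with this $U$ and $D=\Omega$, for all small $L$.
\end{proposition}

\pf (i) By (K4), we can take $t_0$ so small that $D$ is a smooth domain containing all singular points of all elements of $\M$. It suffices to bound the constant in (\ref{rate}) along each sequence $Q^{(L_k)}\to U\in\M$.

Let $\psi$ be a smooth tangent field along $U$, supported near $\partial D$, and let $g_t=\pi(U+t\psi)|_{\partial D}$. Gluing a minimizer for $g_t$ to $\pi(U+t\psi)$ outside $D$ gives
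\[
\E(g_t)\ge\E_0-E_0\big(\pi(U+t\psi);\Omega\setminus D\big).
\]
The right-hand side is smooth in $t$, and equality holds at $t=0$. So (\ref{second}) holds. By Lemma~\ref{l:crit}, $U$ is the unique minimizer in $D$ for its own boundary values (as is known, cf.\ \cite{al}), and it is non-degenerate there. By (K4), $U^{(L_k)}\to U$. Now apply Proposition~\ref{p:rate}(b) and Corollary~\ref{c:sharp}.

(ii) The estimate follows in the same way from Proposition~\ref{p:rate}(a) and Corollary~\ref{c:sharp}.

{\it Density.} Let $\mathcal H$ be a Hilbert space embedded continuously and densely in $C^\infty(\partial\Omega;S_0)$. For instance, put rapidly growing weights on the expansion in eigenfunctions of the Laplacian of $\partial\Omega$. For $g\in\mathcal B$, the function $\mu(\zeta)=\E(\pi(g+\zeta))$ is continuous near $0\in\mathcal H$, by (K4). A lower semicontinuous real function on a Hilbert space has a proximal subgradient at a dense set of points \cite[Chapter 1, Theorem 3.1]{clsw}. That is, there are arbitrarily small $\zeta_0$, with $\zeta_1\in\mathcal H$ and $C$, such that
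\[
\mu(\zeta_0+\zeta)\ge\mu(\zeta_0)+\langle\zeta_1,\zeta\rangle-C\|\zeta\|^2\quad\text{for small }\zeta .
\]
The curves $\pi(g+\zeta_0+t\zeta)$, $\zeta\in\mathcal H$, satisfy the hypotheses of Lemma~\ref{l:crit}. Hence $\pi(g+\zeta_0)\in\mathcal G$.

{\it Openness.} Let $g\in\mathcal G$. We claim that for $g',g''$ in a neighbourhood of $g$, any minimizers $U',U''$ satisfy
\begin{equation}\label{lip}
\|\partial_\nu U'-\partial_\nu U''\|_{C^0(\partial\Omega)}\le C\|g'-g''\|_{C^2}.
\end{equation}
Otherwise there are $g_k',g_k''\to g$ with $\eps_k^2:=k^{-1}\|\partial_\nu U_k'-\partial_\nu U_k''\|_{C^0}>\|g_k'-g_k''\|_{C^2}$. By (K4) and Proposition~\ref{p:rate}(c), $|U_k'-U_k''|\le C\eps_k^2$ near $\partial\Omega$. Boundary estimates for the linear system solved by $U_k'-U_k''$ give the same bound in $C^1$, a contradiction.

Now let $g_t$ be any smooth curve through a point $g'$ of this neighbourhood. Apply (\ref{concave}) with $g_1=g_{\pm t}$ and $g_2=g'$, add the two inequalities, and use (\ref{lip}). This gives (\ref{second}), so $g'\in\mathcal G$. $\Box$

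\section{Degenerate limits}\label{s:deg}

\subsection{Analyticity and an algebraic rate}

We adapt Simon's finite-dimensional reduction \cite{simon} to moving defects.

\begin{proposition}\label{p:loj}
For every $Q_b\in\mathcal B$ there is $\alpha>0$ such that $\dist_{W^{1,2}(\Omega)}(Q^{(L)},\M)\le L^\alpha$ for all small $L$.
\end{proposition}

\pf If not, there are $L_k\to0$ for which the distance exceeds $L_k^{1/k}$, and we may assume $Q_k=Q^{(L_k)}\to U\in\M$. It suffices to bound the distance by $C\eps_k^{\alpha'}$, for some $\alpha'>0$, along a subsequence.

{\it Step 1: an analytic equation.} Let $p_j$ be the singular points of $U$ and $d=\min\{1,\dist(\cdot,\Sing U)\}$. Denote by $C^{l,1/4}_\beta$ the weighted H\"older space of tangent fields along $U$ that are $O(d^\beta)$. Its norm controls $d^{-\beta}\zeta$ in $C^{l,1/4}$ on each dyadic shell around $p_j$ rescaled to unit size, and on the rest of $\overline\Omega$. Let
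\[
X=\{\zeta\in C^{2,1/4}_{5/4}:\zeta=0\text{ on }\partial\Omega\},\qquad Z=C^{0,1/4}_{-3/4}.
\]
Fix disjointly supported cut-offs $\chi_j\in C_c^\infty(\Omega)$ equal to $1$ near $p_j$. For small $\xi=(K_j,q_j)_j$ and $\zeta\in X$, put
\[
\Psi_\xi(x)=x+\sum_j\chi_j(x)q_j,\qquad R_\xi=\exp\sum_j\chi_jK_j,\qquad U_{\xi,\zeta}=\big(R_\xi\cdot\pi(U+\zeta)\big)\circ\Psi_\xi^{-1}.
\]
Let $F(\xi,\zeta)$ be the projection of $R_\xi^T\cdot(\tau(U_{\xi,\zeta})\circ\Psi_\xi)$ onto $T_U\N$. It vanishes exactly when $U_{\xi,\zeta}$ is harmonic away from the points $p_j+q_j$.

Near $p_j$, $F$ is the projection of $\tau(\pi(U+\zeta))$. This is $d^{-2}$ times an analytic function of $U$, $\zeta$ and their scaled derivatives, and it vanishes for $\zeta=0$. Elsewhere the coefficients of $F$ depend analytically on $\xi$. Hence $F$ is an analytic map into $Z$ near $0$, and $D_\zeta F(0)=J_U$.

An elliptic operator that is asymptotically dilation invariant at finitely many points is Fredholm between such spaces, provided the weight is not the homogeneity of a solution of a limiting operator \cite{lm,maz}. By Corollary~\ref{c:neck}(i), the limiting operators are rotated copies of $J_h$. By the Appendix, $5/4$ is not such a homogeneity. Thus $DF(0)$ is Fredholm.

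By the analytic inverse function theorem, there are local coordinates $(s,s')$, with $s$ in the kernel and $s'$ in the range of $DF(0)$, in which $F=(s',F_2(s,s'))$ and $F_2$ has finite-dimensional values. Then $|F_2(s,0)|\le C\|F(s,s')\|$. The \L ojasiewicz inequality \cite[Section 6]{bm} bounds the distance from $s$ to the zero set of $F_2(\cdot,0)$ by a power of $|F_2(s,0)|$. So, for some $\alpha_0\in(0,1]$ and all $(\xi,\zeta)$ near $0$,
\begin{equation}\label{loj}
\dist\big((\xi,\zeta),F^{-1}(0)\big)\le C\|F(\xi,\zeta)\|_Z^{\alpha_0}.
\end{equation}

{\it Step 2: zeros of $F$ near $0$ give elements of $\M$.} The function $E_0(U_{\xi,\zeta};\Omega)$ is smooth in $(\xi,\zeta)$. At a zero of $F$, compute its derivative by integrating by parts outside the balls of radius $r$ around the singular points. There $U_{\xi,\zeta}$ is a rotated hedgehog up to $O(r^{5/4})$, with the corresponding gradient bound. The boundary terms from variations of $\xi$ are the integrals in (\ref{flux}). These vanish for the hedgehog, so they are $O(r^{5/4})$. The terms from variations of $\zeta$, and the contribution of the balls, also tend to zero with $r$. Hence the derivative vanishes.

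Points of a real analytic set near a given point are joined to it, within the set, by piecewise analytic arcs \cite{bm}. So the energy equals $\E_0$ at all zeros near $0$. These maps have boundary values $Q_b$, and hence belong to $\M$.

{\it Step 3: an approximate zero.} Take the map $\hat u_k$ from the proof of Proposition~\ref{p:energy}, with $\rho=\eps_k^{4/7}$. Along a subsequence $q_k^j\to p_j$ and $R_k^j\to R_j$, where by (\ref{neck}) $R_j\cdot h$ is the tangent map of $U$ at $p_j$. Define $\xi_k\to0$ by $q_j=q_k^j-p_j$ and $e^{K_j}=R_k^jR_j^T$. Then $\hat u_k=U_{\xi_k,\zeta_k}$, and Corollary~\ref{c:neck} gives $|\nabla^l\zeta_k|\le C_ld^{3/2-l}$ near the $p_j$. Away from these points $\zeta_k\to0$ in $C^{2,1/4}$, up to the boundary by Lemma~\ref{l:lin}(ii). Therefore $\zeta_k\to0$ in $X$.

Now we estimate $\tau(\hat u_k)$, at distance $r$ from $q_k^j$. It vanishes for $r<\rho$. It is $O(\rho^{-1/2})$ for $\rho\le r\le2\rho$, by (\ref{neck}), and $O(\eps_k^2r^{-4})$ for larger $r$, by (\ref{zest}). In both regions the scaled derivatives obey the same bounds. Near $\partial\Omega$ it is $O(\eps_k^{1/2})$ in $C^{0,1/2}$. Hence
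\[
\|F(\xi_k,\zeta_k)\|_Z\le C\big(\rho^{1/4}+\eps_k^2\rho^{-13/4}+\eps_k^{1/2}\big)\le C\eps_k^{1/7}.
\]
The map $(\xi,\zeta)\mapsto U_{\xi,\zeta}\in W^{1,2}$ is H\"older continuous with exponent $\frac12$, since the first and second derivatives of $U_{\xi,\zeta}$ are $O(r^{-1})$ and $O(r^{-2})$ at its singular points. By (\ref{loj}) and Step 2, $\dist_{W^{1,2}}(\hat u_k,\M)\le C\eps_k^{\alpha_0/14}$. Finally, $\|Q_k-\hat u_k\|_{W^{1,2}}^2\le C\rho$ by Lemma~\ref{l:scales}(ii), (\ref{zest}) and Lemma~\ref{l:lin}. $\Box$

\subsection{An example}

\begin{proposition}\label{p:ex}
Suppose $12a^2<7b^2s_+$. There are a ball $\Omega$ and $Q_b\in\mathcal B$ such that $\M$ consists of a single smooth map $U$, and
\[
\liminf_{L\to0}L^{-1/2}\|Q^{(L)}-U\|_{L^\infty(\Omega)}>0 .
\]
\end{proposition}

\pf {\it Step 1: the data.} The hypothesis says that $3\lambda_2/\lambda_1>2$. Use cylindrical coordinates $(\varrho,\phi,x_3)$ in the half-space $\{x_1>0\}$. The quotient $\int|\nabla\varphi|^2/\int\varrho^{-2}\varphi^2$ can be made arbitrarily close to $1$ for compactly supported $\varphi$: multiply $\cos\phi$ by slowly varying cut-offs in $\log\varrho$ and $x_3$, and approximate. So there is a ball $\Omega\Subset\{x_1>0\}$ whose first Dirichlet eigenpair
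\[
-\Delta\varphi=\mu^2\varrho^{-2}\varphi,\quad\varphi>0,\qquad\text{satisfies}\qquad\mu^2+1<3\lambda_2/\lambda_1 .
\]
Put $\theta=\mu\phi$ and $\Gamma=|\nabla\theta|^2=\mu^2\varrho^{-2}$. Use the frame $n=(\cos\theta,\sin\theta,0)$, $m=(-\sin\theta,\cos\theta,0)$, $e=(0,0,1)$. Let $U=s_+(n\otimes n-\frac13Id)$ and $Q_b=U|_{\partial\Omega}$.

Since $-\Delta n=\Gamma n$, every unit field $n'$ with the same trace satisfies
\[
\int|\nabla n'|^2-|\nabla n|^2=\int|\nabla(n'-n)|^2-\Gamma|n'-n|^2\ge0 .
\]
Equality forces $n'-n=\varphi q$ with $q$ constant, and then $2q\cdot n+\varphi|q|^2=0$. On $\partial\Omega$ this gives $q\parallel e$, and hence $q=0$. By (K2), $\M=\{U\}$.

{\it Step 2: a stability inequality.} Let $K=m\otimes n-n\otimes m$, which is a constant matrix, and put $j(Q)=\nabla Q:[K,Q]$. Let $B=\varphi(e\otimes n-n\otimes e)$. Then $[\partial_iB,B]=-\varphi^2\partial_i\theta\,K$. The variation $e^{tB}\cdot Q$ preserves $f(Q)$ and the boundary values. The second derivative of the energy along it is
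\[
S(Q)=\int_\Omega\sum_i|[\partial_iB,Q]|^2-\varphi^2\nabla\theta\cdot j(Q),
\]
so $S(Q^{(L)})\ge0$. If $Q$ is diagonal in the frame $(n,m,e)$, with entries $Q_n,Q_m,Q_e$, then
\[
S(Q)=2\int_\Omega(Q_n-Q_e)^2|\nabla\varphi|^2+\big((Q_m-Q_e)^2-(Q_n-Q_m)^2\big)\Gamma\varphi^2 .
\]
In particular $S(U)=0$. By (\ref{YW}),
\[
Y(U)=\frac{s_+\Gamma}{\lambda_2}(m\otimes m-e\otimes e)-\frac{3\Gamma}{\lambda_1}U .
\]
Let $I=\int\varrho^{-4}\varphi^2$. Then $\int\Gamma^2\varphi^2=\mu^4I$ and $\int\Gamma|\nabla\varphi|^2=\int\Gamma^2\varphi^2+\frac12\int\varphi^2\Delta\Gamma=(\mu^4+2\mu^2)I$. Therefore
\begin{equation}\label{neg}
\begin{aligned}
S'(U)Y(U)&=4s_+^2\int_\Omega\Big(\frac1{\lambda_2}-\frac3{\lambda_1}\Big)\Gamma|\nabla\varphi|^2+\Big(\frac1{\lambda_2}+\frac3{\lambda_1}\Big)\Gamma^2\varphi^2\\
&=8s_+^2\mu^2I\Big(\frac{\mu^2+1}{\lambda_2}-\frac3{\lambda_1}\Big)<0 .
\end{aligned}
\end{equation}

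{\it Step 3: contradiction.} Suppose that $\|Q-U\|_{L^\infty}=o(\eps)$ along a sequence, where $Q=Q^{(L)}=u+z$. By (K4) and Lemma~\ref{l:lin}, $u\to U$ in $C^1(\overline\Omega)$, $|\nabla z|\le C\eps$ and $\|Q-U\|_{W^{1,2}}\le C\eps$. Moreover $z/\eps^2$ is bounded and converges pointwise to $Y(U)$ in $\Omega$. Write the director of $u$ as $\cos\beta\,(\cos\vartheta,\sin\vartheta,0)+\sin\beta\,e$, where $|\beta|+|\vartheta-\theta|=o(\eps)$.

By (\ref{EL}) and the rotation invariance of $f$, $\dv j(Q)=0$. Differentiating $z:[K,u]=0$ gives $\nabla z:[K,u]=\nabla u:[K,z]$. Hence, in $L^2$,
\[
\begin{aligned}
j(Q)&=2s_+^2\cos^2\beta\,\nabla\vartheta+2\nabla u:[K,z]+\nabla z:[K,z]\\
&=2s_+^2\nabla\vartheta+2\eps^2\nabla U:[K,Y(U)]+o(\eps^2).
\end{aligned}
\]
The field $\nabla U:[K,Y(U)]$ is a constant multiple of $\Gamma\nabla\theta$, which is divergence free. Since $\theta$ is harmonic and $\vartheta=\theta$ on $\partial\Omega$, we get $\|\vartheta-\theta\|_{W^{1,2}}=o(\eps^2)$. Thus, in $L^2$,
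\[
Q-U=\eps^2Y(U)+s_+\beta\,(n\otimes e+e\otimes n)+o(\eps^2).
\]
After an integration by parts, $S'(U)$ is given by integration against a smooth matrix field. It annihilates the term containing $\beta$, because $S$ and $U$ are invariant under the reflection $e\mapsto-e$ of the target. Also $S$ is a quadratic form, and $|S(Q-U)|\le C\|Q-U\|_{L^\infty}\|Q-U\|_{W^{1,2}}=o(\eps^2)$. Therefore
\[
0\le S(Q)=\eps^2S'(U)Y(U)+o(\eps^2),
\]
which contradicts (\ref{neg}). $\Box$

\begin{remark}
The condition $12a^2<7b^2s_+$ holds whenever $a^2c^2/b^4$ is small, that is, close to the temperature at which the isotropic state loses stability. We do not claim that it is necessary for such examples.
\end{remark}

\section*{Appendix}

\noindent{\bf Proof of Lemma~\ref{l:liou}.} Write $n=x/r$ and $v=s_+(\psi\otimes n+n\otimes\psi)$ with $\psi\perp n$. For each $r$, $\psi$ is a tangent field on $\mathbb S^2$. In terms of the nonnegative Hodge Laplacian $\Delta_H$ of $\mathbb S^2$, the Jacobi equation reads
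\[
r^2\partial_r^2\psi+2r\partial_r\psi=(\Delta_H-2)\psi .
\]
The eigenvalues of $\Delta_H$ are $\ell(\ell+1)$, $\ell\ge1$. The eigenfields are the gradients of the spherical harmonics of degree $\ell$ and their rotations by a right angle. Each coefficient of $\psi$ is therefore a combination of the two powers $r^\beta$ with
\[
\beta(\beta+1)=\ell(\ell+1)-2 .
\]
For $\ell=1$ the roots are $0$ and $-1$. For $\ell\ge2$ they satisfy $\beta\ge\frac{\sqrt{17}-1}2>\frac32$ or $\beta\le-\frac{\sqrt{17}+1}2<-2$, and the growth bound excludes them. Hence, with $q^\top=q-(q\cdot n)n$,
\[
\psi=q_1^\top+q_2\times n+r^{-1}\big(q_3^\top+q_4\times n\big)
\]
for constant vectors $q_1,\dots,q_4$.

The first condition in (\ref{linflux}) says that $\int_{\mathbb S^2}\partial_r\psi\cdot Kn=0$ for all $K$. Taking $Kn=q_4\times n$ gives $q_4=0$. On the unit sphere we have $\nabla n:\nabla\psi=\dv_{\mathbb S^2}\psi$ and $\partial_in\cdot\partial_r\psi=\partial_r\psi_i$. After an integration by parts, the second condition becomes
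\[
0=\int_{\mathbb S^2}(\psi+\partial_r\psi)=\frac{8\pi}3q_1 .
\]
So $\psi=q_2\times n+q_3^\top/r$, which is the sum of an infinitesimal rotation and an infinitesimal translation of $n$. $\Box$

\end{document}
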